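\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=2.3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfc}{\mathbf c}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\brk}{\underline{rk}}
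\DeclareMathOperator{\crk}{crk}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\view}{view}

\title{A polynomial separation between tensor rank and border rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $W$-state of order $d$ has rank $d$ and border rank $2$. We show that the ratio between these two ranks can be exponential in the order. For an absolute constant $\varepsilon>0$ and arbitrarily large $r$, we construct tensors of order $O(\log r)$ with border rank at most $r$ and rank at least $r^{1+\varepsilon}$. We also prove that the largest ratio in $(\CC^2)^{\otimes d}$ is $2^{d^{1-o(1)}}$. Both lower bounds hold already for the cactus rank.
\end{abstract}
\maketitle

\section{Introduction}

The rank of a tensor can increase in a limit. One therefore considers, besides the rank $\rk(T)$, the border rank $\brk(T)$, which is the least $r$ such that $T$ is a limit of tensors of rank at most $r$. The basic example in which they differ is the $W$-state
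$$
W_d=\sum_{i=1}^d e_0^{\otimes(i-1)}\otimes e_1\otimes e_0^{\otimes(d-i)}
=\lim_{t\to0}\frac{(e_0+te_1)^{\otimes d}-e_0^{\otimes d}}{t}\in(\CC^2)^{\otimes d},
$$
of rank $d$ and border rank $2$. Since the work of Bini \cite{Bin80}, passing from approximate decompositions to exact ones has been a standard step in algebraic complexity theory. This raises the question of how large $\rk(T)/\brk(T)$ can be \cite[Problem 1]{Zui17}.

Products of $W$-states are the usual test cases. Canino, Casarotti and Santarsiero \cite{CCS25}, improving on \cite{CJZ18,BBCG19}, bounded the rank of $W_{d_1}\otimes\cdots\otimes W_{d_s}$ by $2^{s-1}(d-2s+2)$, where $d_i\geq3$ and $d=\sum d_i$. The border rank is $2^s$, so the ratio is at most $d/2$. Kronecker powers do better: Zuiddam \cite{Zui17} showed that those of $W_d$ have ratio at least $d-o(1)$. For other examples of order three, see \cite{LM17}. To our knowledge, Zuiddam's is the largest ratio in the literature.

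Upper bounds have been studied mostly for forms of degree $d$ and border Waring rank $r$. Ballico and Bernardi \cite{BB17} proposed a bound of order $dr$ for the Waring rank. The bounds $4^rd$ and $r^{O(\sqrt r)}d$ are proved in \cite{DGIJL24} and \cite{Shp25}; see also the survey \cite{DL25}. The examples above leave open the possibility that the rank is always linear in the border rank, up to a factor polynomial in the order.

We show that for tensors this fails by a power of the border rank. Our lower bounds apply to the cactus rank $\crk(T)\leq\rk(T)$, recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. For every sufficiently large $d$ there are an integer $r$, with $2^{cd}\leq r\leq 4^d$, and a tensor $T\in\CC^r\otimes\CC^r\otimes(\CC^2)^{\otimes d}$ such that
$$
\brk(T)\leq r\qquad\text{and}\qquad \rk(T)\geq\crk(T)\geq 2^{cd}\,r\geq r^{1+c/2}.
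$$
\end{theorem}

Every tensor of this format has rank at most $2^dr$, so the theorem is optimal up to the value of $c$. Since $r\leq4^d$, it has the following consequence, with $\varepsilon=c/4$.

\begin{corollary}
There is an $\varepsilon>0$ such that no inequality $\rk(T)\leq d^{C}\brk(T)^{1+\varepsilon}$, with $C$ constant, holds for all tensors of all orders $d$.
\end{corollary}

The two large factors can be removed at a small cost in the exponent. Thus the ratio is nearly exponential even in the space containing $W_d$.

\begin{theorem}\label{thm:qubits}
For every $\varepsilon>0$ and every sufficiently large $d$ there is a nonzero $T\in(\CC^2)^{\otimes d}$ with
$$
\rk(T)\geq\crk(T)\geq 2^{d^{1-\varepsilon}}\,\brk(T).
$$
\end{theorem}

Here the trivial upper bound on the ratio is $2^d$. The fact that cactus rank can exceed border rank at all is due to Buczy\'nska and Buczy\'nski \cite{BuBu15}; see also \cite{HMV20}.

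The proofs reduce to a matrix completion problem. We construct a partially specified matrix whose unspecified entries form a union of $m$ rectangles. Its specified entries can be approximated by matrices of rank one, while every exact completion has rank $2^{\Omega(m)}$. Each rectangle then becomes one tensor factor.

Several ingredients come from earlier work. The passage to tensors extends the degeneration defining Strassen's tensor \cite{Str87}. Bounding the rank of a completion through an entrywise product is familiar from the theory of the Haemers bound \cite{Hae79}. One factor of our auxiliary matrix is modelled on Razborov's rank method \cite{Raz90}, as developed by Pitassi and Robere \cite{PR17}. It uses Tseitin's parity constraints \cite{Tse68} together with the equality gadget of \cite{dRMN20}. The use of curves with many rational points to multiply at linear cost goes back to \cite{CC88}; a related use of number fields in communication complexity appears in \cite{GH26}.

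\subsection*{Outline of the paper}
Section \ref{sec:prelim} fixes notation and defines the completion problem. Section \ref{sec:system} constructs hard instances of it, the main estimate being Proposition \ref{prop:gap}. In Section \ref{sec:ranks} we turn these instances into tensors and prove Theorems \ref{thm:main} and \ref{thm:qubits}. Section \ref{sec:remarks} discusses submultiplicativity and the limits of the method.

\section{Preliminary notions}\label{sec:prelim}

Tensors and matrices are complex. Finite fields serve only to build index sets. We write $[a,b]=\{a,\dots,b\}$ and $[n]=[1,n]$. The symbol $\mathbf 1(\mathsf P)$ is $1$ if the statement $\mathsf P$ holds and $0$ otherwise. We denote by $M\circ K$ the entrywise product of two matrices. It is a submatrix of their Kronecker product, so
\begin{equation}\label{eq:hadamard}
\rk(M\circ K)\leq\rk(M)\rk(K).
\end{equation}

The \emph{cactus rank} $\crk(T)$ of $T\in V_1\otimes\cdots\otimes V_d$ is the least length of a zero-dimensional subscheme $Z$ of the Segre variety $\PP V_1\times\cdots\times\PP V_d$ whose linear span contains $T$. Requiring $Z$ to be reduced gives the rank. Grouping several factors into one enlarges the Segre variety, and hence cannot increase the cactus rank.

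\begin{lemma}\label{lem:cactus}
Suppose that $T$ lies in the span of $Z$, and let $g_j\in V_j^*$ be linear forms vanishing at no point of $Z$. Then there is a linear functional $\mu$ on the ring $\cO_Z$ of functions on $Z$ such that
$$
T(f_1,\dots,f_d)=\mu\Bigl(\frac{f_1}{g_1}\cdots\frac{f_d}{g_d}\Bigr)\qquad\text{for all }f_j\in V_j^*.
$$
\end{lemma}
\begin{proof}
Restriction to $Z$ followed by division by $g_1\cdots g_d$ is a linear map $V_1^*\otimes\cdots\otimes V_d^*\to\cO_Z$. Its kernel consists of the linear equations of $Z$, which vanish at $T$. So $T$ defines a functional on the image, and we extend it to $\cO_Z$.
\end{proof}

We now introduce the completion problem.

\begin{definition}\label{def:system}
A \emph{system of width $m$} consists of finite sets $\cI,\cJ$, an integer \emph{level} $w(\cdot)$ for each of their elements, and subsets $X_p,Y_{p'}\subseteq[m]$ for $p\in\cI$, $p'\in\cJ$. A pair $(p,p')$ is \emph{visible} if $X_p\cap Y_{p'}=\emptyset$. We require that
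\begin{equation}\label{eq:order}
w(p)\geq w(p')\quad\text{for every visible pair }(p,p').
\end{equation}
An \emph{$N$-completion} of a system $\cS$ is a block matrix $M=(M_{p,p'})_{p\in\cI,p'\in\cJ}$, with blocks of size $N\times N$, such that
$$
M_{p,p'}=\mathbf 1\bigl(w(p)=w(p')\bigr)\,\Id_N\quad\text{for every visible pair }(p,p').
$$
We define $\gap(\cS)$ as the infimum of $\rk(M)/N$ over all $N\geq1$ and all $N$-completions $M$.
\end{definition}

By \eqref{eq:order}, the visible entries of the rank one matrix $(t^{w(p)-w(p')})$ tend to the prescribed values as $t\to0$. Thus $\gap(\cS)$ measures how much more an exact completion costs than an approximate one. We will follow one small example through the paper.

\begin{example}\label{ex:1}
Take $\cI=\cJ=[0,m]$, $w(p)=p$, $X_p=[p+1,m]$ and $Y_{p'}=[1,p']$. A pair is visible exactly when $p\geq p'$. Every completion is block triangular with identity blocks on the diagonal, so the gap is $m+1$.

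No system of width $m$ contains a longer triangular pattern. Suppose that the levels $w(p_i)=w(p_i')$ increase strictly with $i$, and that $(p_i,p_j')$ is visible for $i\geq j$. By \eqref{eq:order}, $X_{p_i}$ meets $Y_{p'_{i+1}}$, while it avoids $\bigcup_{j\leq i}Y_{p'_j}$. These unions therefore increase strictly, and there are at most $m+1$ of them.
\end{example}

We quote two existence results.

\begin{theorem}[Garcia--Stichtenoth \cite{GS96}]\label{thm:GS}
For every prime power $\ell$ and every $j\geq1$ there is a smooth, projective, geometrically irreducible curve over $\FF_{\ell^2}$ of genus at most $\ell^j$ with at least $(\ell-1)\ell^j$ rational points.
\end{theorem}

For a set $I$ of vertices of a graph, $\partial I$ denotes the set of edges with exactly one endpoint in $I$.

\begin{theorem}[Existence of expanders; see \cite{Bol88}]\label{thm:expander}
There is a constant $0<\eta\leq1$ such that, for every $n\geq2$, some simple graph on $[n]$ of maximum degree at most $4$ satisfies $|\partial I|\geq\eta|I|$ whenever $|I|\leq n/2$.
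\end{theorem}

\section{Building the system}\label{sec:system}

Our aim is a system with $2^k$ levels, width $O(k)$ and gap exponential in $k$. We first express the inequality $w\geq w'$ as the solvability of one homogeneous equation. We then check that equation by a small number of local tests.

\begin{definition}\label{def:datum}
Let $q\geq5$ be an odd prime power such that $-1$ is not an eighth power in $\FF_q$. A \emph{$(k,n,q)$-datum} consists of a commutative $\FF_q$-algebra $\cO$, algebra homomorphisms
$$
\pi\colon\cO\to\FF_q[[\tau]]\qquad\text{and}\qquad \cO\to\FF_q,\ f\mapsto f(P_i)\quad(i\in[n]),
$$
and finite-dimensional subspaces $B\subseteq L\subseteq\cO$, with $1\in B$, such that:
\begin{enumerate}
\item[(D1)] $\dim B\geq k$, and $\ord\pi(\beta)\leq2k$ for every nonzero $\beta\in B$;
\item[(D2)] $\pi$ induces a surjection $L\to\FF_q[[\tau]]/(\tau^{24k})$;
\item[(D3)] every nonzero element of $L^{16}$ vanishes at no more than $n/2$ of the $P_i$.
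\end{enumerate}
Here $L^j$ is the span of the products of $j$ elements of $L$.
\end{definition}

Since $1\in L$, the spaces $L^j$ increase with $j$. In particular $B$ embeds in $\FF_q^n$ by (D3), so $n\geq k$.

\begin{lemma}\label{lem:data}
\leavevmode
\begin{enumerate}
\item Let $\ell=3^7$. For every $k=\ell^j$ with $j\geq1$ there is a $(k,832k,\ell^2)$-datum.
\item Let $s,h\geq2$, and let $q$ be the least odd power of $3$ with $q\geq768sh$. There is an $(h^s,q^s,q)$-datum.
\end{enumerate}
\end{lemma}
\begin{proof}
An eighth root of $-1$ has multiplicative order $16$. No such element exists in either field, since $3^{14}\equiv9\pmod{16}$ and odd powers of $3$ are congruent to $3$ modulo $4$.

(1) On the curve of Theorem \ref{thm:GS}, whose genus is at most $k$, choose distinct rational points $P,Q,P_1,\dots,P_n$ with $n=832k$. Let $\cO$ be the ring of functions regular away from $Q$, and let $\pi$ be expansion in a local parameter at $P$. Take the Riemann--Roch spaces $B=H^0(2kQ)$ and $L=H^0(26kQ)$.

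By Riemann--Roch, $\dim B\geq k+1$. A nonzero element of $H^0(aQ)$ has at most $a$ zeros, counted with multiplicity. This gives (D1), and also (D3) because $L^{16}\subseteq H^0(416kQ)$. The divisors $26kQ$ and $26kQ-24kP$ have degree at least twice the genus. Hence $H^0(26kQ-24kP)$ has codimension $24k$ in $L$, which is (D2).

(2) Put $k=h^s$, $\cO=\FF_q[t_1,\dots,t_s]$ and $\pi(t_j)=\tau^{h^{j-1}}$, and let the $P_i$ be all the points of $\FF_q^s$. Let $B$ and $L$ consist of the polynomials whose degree in each variable is less than $h$ and less than $24h$, respectively.

Writing exponents in base $h$ shows that $\pi$ maps $B$ bijectively onto the polynomials of degree less than $k$. It also shows that each $\tau^e$ with $e<24k$ is the image of a monomial in $L$. Finally, elements of $L^{16}$ have total degree less than $384sh\leq q/2$, so (D3) follows from the Schwartz--Zippel lemma.
\end{proof}

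Fix a $(k,n,q)$-datum for the rest of the section. Write each $w\in[0,2^k-1]$ in binary as $w_0w_1\cdots w_{k-1}$, with $w_0$ the most significant digit. By (D2) we can choose $u_w\in L$ with
$$
\pi(u_w)\equiv\sum_{j=0}^{k-1}w_j\tau^{8j}\pmod{\tau^{24k}}.
$$
Consider the finite vector space
$$
V=B\times L^2\times\{\gamma\in L^9\mid\ord\pi(\gamma)\geq24k\}.
$$
For $v\in L$ and $z=(\beta,\alpha,\gamma)\in V$, put
$$
\Phi(v;z)=\alpha^8-v\beta^8-\beta^7\gamma\in L^{16}.
$$

\begin{lemma}\label{lem:equation}
Let $w,w'\in[0,2^k-1]$ and $v=u_w-u_{w'}$.
\begin{enumerate}
\item If $w<w'$, every $z\in V$ with $\Phi(v;z)=0$ has $\beta=0$.
\item If $w\geq w'$, there is a subspace $V_{w,w'}\subseteq V$ on which $\Phi(v;\cdot)$ vanishes and which projects isomorphically onto $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $w\neq w'$, let $j$ be the first position where their digits differ. Then $\pi(v)=\pm\tau^{8j}(1+O(\tau))$, where the sign is that of $w-w'$.

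(1) Suppose that $\beta\neq0$, and let $a$ be the lowest nonzero coefficient of $\pi(\beta)$. By (D1), the series $\pi(v\beta^8)$ has order at most $8(k-1)+16k<24k$, and its lowest coefficient is $-a^8$. It is congruent to $\pi(\alpha)^8$ modulo $\tau^{24k}$. Hence $-1$ is an eighth power in $\FF_q$, a contradiction.

(2) The series $\pi(v)$ has an eighth root. This is clear if $w=w'$, and follows from Hensel's lemma otherwise, since $q$ is odd. By (D2) there is a $\zeta\in L$ with $\ord\pi(\zeta^8-v)\geq24k$. The subspace
$$
V_{w,w'}=\bigl\{(\beta,\ \beta\zeta,\ \beta(\zeta^8-v))\mid\beta\in B\bigr\}
$$
has the required properties.
\end{proof}

The equation $\Phi=0$ can be tested at each $P_i$ separately. To enforce $\beta\neq0$ by tests of the same kind, we impose contradictory parity constraints and waive the $i$-th one whenever $\beta(P_i)\neq0$.

Let $E$ be the edge set of a graph on $[n]$ as in Theorem \ref{thm:expander}, so that $|E|\leq2n$. For an integer $\lambda\geq2$, set
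$$
\cI=\cJ=[0,2^k-1]\times V\times[\lambda]^E.
$$
The level of $p=(w,x,\kappa)$ is $w$. To a pair $p=(w,x,\kappa)$, $p'=(w',x',\kappa')$ we associate
$$
v=u_w-u_{w'},\qquad z=x-x'=(\beta,\alpha,\gamma),\qquad
\epsilon_e=\begin{cases}1,&\kappa_e=\kappa'_e,\\-1,&\kappa_e\neq\kappa_e',\end{cases}
$$
and the signs $\sigma_1=-\prod_{e\ni1}\epsilon_e$ and $\sigma_i=\prod_{e\ni i}\epsilon_e$ for $i\geq2$. The pair \emph{passes the $i$-th test} if
\begin{equation}\label{eq:test}
\Phi(v;z)(P_i)=0\qquad\text{and}\qquad\bigl(\beta(P_i)\neq0\ \text{ or }\ \sigma_i=1\bigr).
\end{equation}
This is a condition on $\view_i(p)$ and $\view_i(p')$ alone, where
$$
\view_i(p)=\bigl(u_w(P_i),\,x(P_i),\,(\kappa_e)_{e\ni i}\bigr)\in\Omega_i\coloneqq\FF_q^4\times[\lambda]^{\deg i}.
$$
The same formulas define the test for any two elements of $\Omega_i$. Identify the set $\{(i,\omega)\mid i\in[n],\ \omega\in\Omega_i\}$ with $[m]$, and put
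$$
X_p=\{(i,\view_i(p))\mid i\in[n]\},\qquad
Y_{p'}=\{(i,\omega)\mid(\omega,\view_i(p'))\text{ fails the $i$-th test}\}.
$$
Then a pair is visible if and only if it passes all $n$ tests.

\begin{lemma}\label{lem:system}
These data form a system $\cS_\lambda$ whose width satisfies $n\leq m\leq nq^4\lambda^4$.
\end{lemma}
\begin{proof}
Only \eqref{eq:order} needs proof. For a visible pair, $\Phi(v;z)$ vanishes at every $P_i$, so it is zero by (D3). Each edge has two endpoints, so $\prod_i\sigma_i=-1$. Hence some $\sigma_i$ equals $-1$, and the corresponding test gives $\beta\neq0$. By Lemma \ref{lem:equation}(1), $w\geq w'$.
\end{proof}

By Example \ref{ex:1}, we cannot find a long triangular pattern among the visible entries. We will create one by multiplying a completion entrywise by a suitable matrix.

\begin{proposition}\label{prop:gap}
We have
$$
\gap(\cS_\lambda)\geq2^{k-2}\,(1-1/\lambda)^{2n}\,(1+q\lambda^{-\eta})^{-n}.
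$$
\end{proposition}
\begin{proof}
Define matrices indexed by $\cI\times\cJ$ by
\begin{align*}
H(p,p')&=\mathbf 1(z=0)-\mathbf 1(w\geq w'\text{ and }z\in V_{w,w'}),\\
F_I(p,p')&=\prod_{e\in E}\epsilon_e\cdot\prod_{i\in I}\bigl(\sigma_i\,\mathbf 1(\beta(P_i)=0)\bigr)\qquad(I\subseteq[n]),
\end{align*}
and set $F=\sum_{|I|\leq n/2}F_I$ and $K=H\circ F$. Since $\epsilon_e^2=1$, we have
\begin{equation}\label{eq:FI}
F_I(p,p')=(-1)^{\mathbf 1(1\in I)}\prod_{i\in I}\mathbf 1(\beta(P_i)=0)\prod_{e\notin\partial I}\epsilon_e.
\end{equation}
We establish three properties of $K$.

\smallskip
\emph{(a) If $w\geq w'$ and $K(p,p')\neq0$, then $(p,p')$ is visible.}
Since $H(p,p')\neq0$, the vector $z$ is a nonzero element of $V_{w,w'}$. Thus $\Phi(v;z)=0$ and $\beta\neq0$. By (D3), the set $I_0=\{i\mid\beta(P_i)=0\}$ has at most $n/2$ elements. All its subsets therefore occur in the sum defining $F$, and
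$$
F(p,p')=\prod_{e\in E}\epsilon_e\prod_{i\in I_0}(1+\sigma_i).
$$
As this is nonzero, $\sigma_i=1$ for all $i\in I_0$. So every test \eqref{eq:test} is passed.

\smallskip
\emph{(b) We have $\rk(K)\leq2|V|\,\lambda^{|E|}(1+q\lambda^{-\eta})^n$.}
The matrix $\mathbf 1(z=0)$ has rank $|V|$. For fixed $w\geq w'$, the block $\mathbf 1(z\in V_{w,w'})$ records whether $x$ and $x'$ lie in the same coset of $V_{w,w'}$. Its rank is $|V|/|B|\leq4^{-k}|V|$. There are at most $4^k$ such blocks, so $\rk(H)\leq2|V|$.

By \eqref{eq:FI}, a row of $F_I$ is determined by $|I|$ elements of $\FF_q$ and the labels $\kappa_e$ with $e\notin\partial I$. By expansion,
$$
\rk(F)\leq\sum_{|I|\leq n/2}q^{|I|}\lambda^{|E|-|\partial I|}
\leq\lambda^{|E|}\sum_{I\subseteq[n]}(q\lambda^{-\eta})^{|I|}
=\lambda^{|E|}(1+q\lambda^{-\eta})^n.
$$
Now apply \eqref{eq:hadamard}.

\smallskip
\emph{(c) The block $K_w$ of $K$ with both levels equal to $w$ has rank at least $\frac12|V|(\lambda-1)^{|E|}$.}
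View $K_w$ as an operator on $\CC^V\otimes(\CC^\lambda)^{\otimes E}$, and let $J$ be the $\lambda\times\lambda$ all-ones matrix. By \eqref{eq:FI}, the summand of $K_w$ indexed by $I$ is a tensor product of operators. Its factor at an edge $e$ is $J$ if $e\in\partial I$, and $2\,\Id-J$ otherwise.

If $0<|I|\leq n/2$, then $\partial I\neq\emptyset$, so this summand vanishes on $\CC^V\otimes(\ker J)^{\otimes E}$. On that subspace $K_w$ therefore acts as $2^{|E|}H_w\otimes\Id$, where
$$
H_w=\Id-\bigl(\mathbf 1(x-x'\in V_{w,w})\bigr)_{x,x'\in V}.
$$
Since $\rk(H_w)\geq|V|-|V|/|B|\geq|V|/2$ and $\dim\ker J=\lambda-1$, this proves (c).

\smallskip
Let now $M$ be an $N$-completion, and let $M'$ be the block matrix with blocks $K(p,p')M_{p,p'}$. It is the entrywise product of $M$ with a matrix obtained from $K$ by repeating rows and columns. Hence $\rk(M')\leq\rk(K)\rk(M)$.

Group the rows and columns of $M'$ by level. By (a), the blocks with $w>w'$ vanish and the diagonal blocks are $K_w\otimes\Id_N$. So $M'$ is block triangular, and (c) gives
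$$
\rk(M')\geq2^{k}N\cdot\tfrac12|V|(\lambda-1)^{|E|}.
$$
Dividing by the bound in (b) and using $|E|\leq2n$ concludes the proof.
\end{proof}

\begin{corollary}\label{cor:gap}
If $k\geq20$ and $\lambda=\lceil(20qn/k)^{1/\eta}\rceil$, then $\gap(\cS_\lambda)\geq2^{3k/4}$.
\end{corollary}
\begin{proof}
We have $q\lambda^{-\eta}\leq k/(20n)$ and $\lambda\geq100n/k$. Hence $(1+q\lambda^{-\eta})^n\leq e^{k/20}$ and $(1-1/\lambda)^{2n}\geq e^{-4n/\lambda}\geq e^{-k/25}$. The gap is thus at least $2^{k-2}e^{-0.09k}\geq2^{0.87k-2}\geq2^{3k/4}$.
\end{proof}

\section{Separating the ranks}\label{sec:ranks}

We first attach a tensor to an arbitrary system, and then specialize to the systems of Section \ref{sec:system}.

\subsection*{The tensor of a system}
Let $\cS$ be a system of width $m$ and let $b\geq2$ be a power of $2$. Identify $\CC^b$ with $(\CC^2)^{\otimes\log_2b}$. Let $y_1,\dots,y_b$ be its standard product basis, and put $y_0=-(e_0+e_1)^{\otimes\log_2b}$. These $b+1$ vectors have rank one and satisfy
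\begin{equation}\label{eq:relation}
y_0+y_1+\cdots+y_b=0.
\end{equation}
For $\bfa\in[0,b]^m$ write $y_\bfa=y_{a_1}\otimes\cdots\otimes y_{a_m}$. For $X\subseteq[m]$, let $\bfa^X$ be obtained from $\bfa$ by replacing the entries indexed by $X$ with $0$. Let $A$ and $A'$ have bases $e_{p,\bfa}$ and $e'_{p',\bfa}$, indexed by $\cI\times[0,b]^m$ and $\cJ\times[0,b]^m$. In $A\otimes A'\otimes(\CC^b)^{\otimes m}$ define
$$
\Gamma_{p,p'}=\sum_{\bfa\in[0,b]^m}e_{p,\bfa^{X_p}}\otimes e'_{p',\bfa^{Y_{p'}}}\otimes y_\bfa,
\qquad
T(\cS,b)=\sum_{w(p)=w(p')}\Gamma_{p,p'}.
$$

\begin{proposition}\label{prop:border}
As a tensor in $A\otimes A'\otimes(\CC^2)^{\otimes m\log_2b}$, the tensor $T(\cS,b)$ has border rank at most $(b+1)^m$.
\end{proposition}
\begin{proof}
If $i\in X_p\cap Y_{p'}$, the index $a_i$ occurs in $\Gamma_{p,p'}$ only through $y_{a_i}$. By \eqref{eq:relation}, $\Gamma_{p,p'}=0$ unless $(p,p')$ is visible. For $t\neq0$, the tensor
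\begin{equation}\label{eq:curve}
T(t)=\sum_{\bfa}\Bigl(\sum_pt^{w(p)}e_{p,\bfa^{X_p}}\Bigr)\otimes\Bigl(\sum_{p'}t^{-w(p')}e'_{p',\bfa^{Y_{p'}}}\Bigr)\otimes y_\bfa
=\sum_{p,p'}t^{w(p)-w(p')}\,\Gamma_{p,p'}
\end{equation}
has rank at most $(b+1)^m$. By \eqref{eq:order} it is a polynomial in $t$, and its constant term is $T(\cS,b)$.
\end{proof}

Linear maps on the factors can increase the cactus rank, so we state the lower bound in a form that allows for them.

\begin{proposition}\label{prop:cactus}
Let $T'\in U\otimes U'\otimes(\CC^b)^{\otimes m}$. Suppose that some linear maps $U\to A$ and $U'\to A'$ send $T'$ to $T=T(\cS,b)$. Then $\crk(T')\geq b^m\gap(\cS)$.
\end{proposition}
\begin{proof}
Let $Z$ be a scheme of length $\crk(T')$ whose span contains $T'$. Choose $g\in(\CC^b)^*$ that is nonzero at $y_1,\dots,y_b$ and at each of the last $m$ components of every point of $Z$. Apply Lemma \ref{lem:cactus} to $T'$, with $g$ on the last $m$ factors and general forms on the first two. Composing with the duals of the given maps, we obtain linear maps $\varphi\colon A^*\to\cO_Z$, $\varphi'\colon A'^*\to\cO_Z$ and $\chi_i\colon(\CC^b)^*\to\cO_Z$ with $\chi_i(g)=1$ and
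$$
T(f,f',f_1,\dots,f_m)=\mu\Bigl(\varphi(f)\,\varphi'(f')\prod_{i=1}^m\chi_i(f_i)\Bigr).
$$
Define $\xi_1,\dots,\xi_b\in(\CC^b)^*$ by $\xi_j(y_{j'})=\mathbf 1(j=j')\,g(y_j)$ for $j,j'\in[b]$. For $\bfc,\bfc'\in[b]^m$ put
$$
\rho_{p,\bfc}=\varphi\bigl(e^*_{p,\bfc^{X_p}}\bigr)\prod_{i\in X_p}\chi_i(\xi_{c_i}),\qquad
\rho'_{p',\bfc'}=\varphi'\bigl(e'^{\,*}_{p',\bfc'^{\,Y_{p'}}}\bigr)\prod_{i\in Y_{p'}}\chi_i(\xi_{c'_i}),
$$
where stars denote dual bases. The matrix with entries $\mu(\rho_{p,\bfc}\,\rho'_{p',\bfc'})$ has rank at most $\dim\cO_Z=\crk(T')$.

Suppose that $(p,p')$ is visible. Then no $\chi_i$ occurs twice in the product, so the entry is a value of $T$:
$$
\mu(\rho_{p,\bfc}\,\rho'_{p',\bfc'})=T\bigl(e^*_{p,\bfc^{X_p}},\,e'^{\,*}_{p',\bfc'^{\,Y_{p'}}},\,f_1,\dots,f_m\bigr),\qquad
f_i=\begin{cases}\xi_{c_i},&i\in X_p,\\ \xi_{c_i'},&i\in Y_{p'},\\ g,&\text{otherwise.}\end{cases}
$$
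This is zero if $w(p)\neq w(p')$. If the levels agree, it is the sum of $\prod_if_i(y_{a_i})$ over those $\bfa$ with $a_i=c_i$ for $i\notin X_p$ and $a_i=c_i'$ for $i\notin Y_{p'}$. The sum factors over $i$. In the three cases above, the $i$-th factor is respectively
$$
\xi_{c_i}(y_{c_i'}),\qquad \xi_{c_i'}(y_{c_i}),\qquad \mathbf 1(c_i=c_i')\,g(y_{c_i}),
$$
and these three numbers are equal. After dividing the row $(p,\bfc)$ by $\prod_ig(y_{c_i})$, we therefore have a $b^m$-completion of $\cS$. Its rank is at least $b^m\gap(\cS)$.
\end{proof}

\begin{example}
For the system of Example \ref{ex:1} with $m=1$, relation \eqref{eq:relation} gives
$$
T(\cS,b)=\sum_{a=1}^b\bigl(e_{0,0}\otimes(e'_{0,a}-e'_{0,0})+(e_{1,a}-e_{1,0})\otimes e'_{1,0}\bigr)\otimes y_a.
$$
This is Strassen's tensor \cite{Str87}. The two propositions recover the upper bound $b+1$ for its border rank and the lower bound $2b$ for its rank. For general $m$ they give a ratio of at least $m+1-o(1)$ as $b\to\infty$.
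\end{example}

\subsection*{The polynomial separation}
In both main theorems we will use the following estimate. If a system $\cS$ of width $m$ has $\gap(\cS)\geq2^{3k/4}$, and $b\geq20m/k$, then $(1+1/b)^m\leq e^{k/20}\leq2^{k/12}$. Consequently
\begin{equation}\label{eq:ratio}
b^m\gap(\cS)\geq2^{2k/3}(b+1)^m.
\end{equation}

\begin{theorem*}[Theorem \ref{thm:main}]
There is a $c>0$ such that, for every large $d$, some $r$ with $2^{cd}\leq r\leq4^d$ and some $T\in\CC^r\otimes\CC^r\otimes(\CC^2)^{\otimes d}$ satisfy $\brk(T)\leq r$ and $\crk(T)\geq2^{cd}r$.
\end{theorem*}
\begin{proof}
Take the data of Lemma \ref{lem:data}(1), with $k=\ell^j$, and let $\cS$ be the system of Corollary \ref{cor:gap}. The numbers $q$ and $n/k$ are absolute constants, and hence so is $\lambda$. By Lemma \ref{lem:system}, $k\leq m\leq C_0k$ for an absolute constant $C_0$.

Fix a power of two $b\geq20C_0$, and put $C_1=C_0\log_2b$ and $c=2/(3\ell C_1)$. Given a large $d$, let $k$ be the largest power of $\ell$ with $C_1k\leq d$. Then $m\log_2b\leq d$ and $2k/3\geq cd$. The integer $r=(b+1)^m$ satisfies
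$$
2^{cd}\leq2^k\leq r\leq b^{2m}\leq4^d.
$$

By Proposition \ref{prop:border}, $T(\cS,b)$ has border rank at most $r$. Its flattenings thus have rank at most $r$, so it involves only subspaces of $A$ and $A'$ of dimension at most $r$. Projecting onto them does not increase border rank. We may therefore replace $A$ and $A'$ by $\CC^r$. Let $T$ be the result of doing so and tensoring with $d-m\log_2b$ copies of $e_0$. Then $\brk(T)\leq r$.

Group the added factors with the first one, and group the other copies of $\CC^2$ back into $m$ copies of $\CC^b$. The resulting tensor satisfies the hypothesis of Proposition \ref{prop:cactus}. By \eqref{eq:ratio}, $\crk(T)\geq2^{2k/3}r\geq2^{cd}r$.
\end{proof}

\subsection*{Passing to qubits}
To split the two large factors, we need the sets $X_p$ and $Y_{p'}$ to have a short description.

\begin{definition}
Let $\cS$ be a system of width $m$ with levels in $[0,2^k-1]$. A \emph{description of size $S$} is a pair $\cF,\cF'$ of Boolean formulas in conjunctive normal form, on disjoint sets of variables, with the following properties.
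\begin{enumerate}
\item Each formula has at most $S$ variables and $S$ clauses, and each variable occurs in at most three clauses.
\item Each formula has $k+m$ distinguished variables, encoding an integer in binary and a subset of $[m]$.
\item The pairs encoded by the satisfying assignments of $\cF$ are exactly the pairs $(w(p),X_p)$. Those of $\cF'$ are exactly the pairs $(w(p'),Y_{p'})$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:description}
Fix $s\geq2$. For large $h$ and $k=h^s$, the system given by Lemma \ref{lem:data}(2) and Corollary \ref{cor:gap} can be chosen to have a description of size $O_s(kh^{C})$, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Here $q=O_s(h)$, $n=O_s(k)$ and $\lambda=O_s(h^{1/\eta})$. Choose monomials $\mathfrak m_j\in L$ with $\pi(\mathfrak m_j)=\tau^{8j}$, and take $u_w=\sum_jw_j\mathfrak m_j$. The space $L^j$ consists of all polynomials of degree at most $j(24h-1)$ in each variable.

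Consider a Boolean circuit whose inputs are the digits of $w$, the $O_s(k)$ coefficients of the three components of $x$, and the labels $\kappa_e$. It first checks that the inputs encode an element of $\cI$. Apart from checking the individual symbols, this means checking the order condition in the definition of $V$, which takes $O_s(k)$ field additions.

It then evaluates $u_w$ and the components of $x$ on $\FF_q^s$, one variable at a time. All individual degrees are less than $q$, so this takes $O(sq^{s+1})=O_s(kh)$ field operations. Finally it computes the $m$ bits of $X_p$, or those of $Y_p$. Each of these bits is a function of a single view.

Using tables, a field operation or a function of one view costs $(q\lambda)^{O(1)}$ gates of fan-in at most two. The circuit therefore has size $O_s(kh^C)$ with $C$ absolute. Introduce one variable for each input and each gate, with clauses expressing the gate relations and the success of the checks. Then give each occurrence of a variable its own copy, and link the copies by a cycle of implications, as in \cite{Tov84}. This increases the size by a constant factor, and each variable now occurs in at most three clauses.
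\end{proof}

\begin{proposition}\label{prop:qubits}
Let $\cS$ have levels in $[0,2^k-1]$, a description of size $S$, and $\gap(\cS)\geq2^{3k/4}$. There is an absolute constant $C_2$ such that, for every $d\geq C_2S^6/k^5$, some nonzero $T\in(\CC^2)^{\otimes d}$ satisfies $\crk(T)\geq2^{2k/3}\brk(T)$.
\end{proposition}
\begin{proof}
\emph{Step 1: a system indexed by all assignments.}
Form a list consisting of:
\begin{itemize}
\item the clauses of $\cF$ and $\cF'$;
\item for each $i\in[m]$, the clause with two literals saying that $i$ is not in both of the encoded subsets;
\item for each variable $\nu$ of either formula, the tautology $\nu\vee\neg\nu$.
\end{itemize}
Index this list by $[m^*]$, where $m^*\leq5S$. Each variable occurs in at most five of its clauses.

Let $\omega$ and $\omega'$ range over all assignments to the variables of $\cF$ and $\cF'$, respectively. Their levels are the integers they encode. Let $X_\omega\subseteq[m^*]$ be the set of clauses in which $\omega$ makes no literal true, and define $Y_{\omega'}$ in the same way.

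A pair $(\omega,\omega')$ is visible exactly when it satisfies all the clauses. Equivalently, $\omega$ and $\omega'$ satisfy their formulas and encode disjoint subsets of $[m]$. So \eqref{eq:order} holds, and we have a system $\cS^*$ of width $m^*$. For each $p$ and each $p'$, choose a satisfying assignment encoding $(w(p),X_p)$ or $(w(p'),Y_{p'})$. Selecting the corresponding block rows and columns turns a completion of $\cS^*$ into one of $\cS$. Hence $\gap(\cS^*)\geq\gap(\cS)$.

Let $b$ be a power of two with $100S/k\leq b<200S/k$, so that \eqref{eq:ratio} applies to $\cS^*$.

\smallskip
\emph{Step 2: one factor for each variable.}
Let $\mathcal C_\nu\subseteq[m^*]$ be the set of clauses containing $\nu$. Let $A_\nu$ have a basis indexed by $\{0,1\}\times[0,b]^{\mathcal C_\nu}$, so that $D_\nu\coloneqq\dim A_\nu\leq2(b+1)^5$. For $\bfa\in[0,b]^{m^*}$ and $\theta\in\{0,1\}$, define $\bfa(\nu,\theta)\in[0,b]^{\mathcal C_\nu}$ as follows. Its $i$-th entry is $a_i$ if setting $\nu=\theta$ makes a literal of the $i$-th clause true, and $0$ otherwise.

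If $\nu$ is the digit of weight $2^j$ in the level, put $n_\nu=2^j$ for $\cF$ and $n_\nu=-2^j$ for $\cF'$. Put $n_\nu=0$ for all other variables. Define
$$
v_{\nu,\bfa}(t)=e_{0,\bfa(\nu,0)}+t^{n_\nu}e_{1,\bfa(\nu,1)}\in A_\nu,\qquad
T^\sharp(t)=\sum_{\bfa}\Bigl(\bigotimes_\nu v_{\nu,\bfa}(t)\Bigr)\otimes y_\bfa.
$$
Expanding the product gives one term for each pair $(\omega,\omega')$, with coefficient $t^{w(\omega)-w(\omega')}$. If the pair violates the $i$-th clause, then $a_i$ occurs only in $y_\bfa$, and the term vanishes by \eqref{eq:relation}. So $T^\sharp(t)$ is a polynomial in $t$.

Let $A$ be the first factor of $T(\cS^*,b)$. Define a linear map $\bigotimes_{\nu\in\cF}A_\nu\to A$ by sending $\bigotimes_\nu e_{\omega_\nu,\bfc_\nu}$ to $e_{\omega,\bfc}$. Here $c_i$ is the largest $i$-th entry of the tuples $\bfc_\nu$ with $i\in\mathcal C_\nu$, and $c_i=0$ if there is no such tuple. This map sends $\bigotimes_\nu e_{\omega_\nu,\bfa(\nu,\omega_\nu)}$ to $e_{\omega,\bfa^{X_\omega}}$. Together with the analogous map for $\cF'$, it therefore sends $T^\sharp(0)$ to $T(\cS^*,b)$.

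\smallskip
\emph{Step 3: replacing vectors by weighted $W$-states.}
For $v\in A_\nu\cong\CC^{D_\nu}$, write
$$
\Pi_\delta(v)\coloneqq\bigotimes_{j=1}^{D_\nu}(e_0+\delta v_je_1)=e_0^{\otimes D_\nu}+\delta\,\iota_\nu(v)+O(\delta^2).
$$
The map $\iota_\nu\colon A_\nu\to(\CC^2)^{\otimes D_\nu}$ is linear and injective. Let $T^\flat(t)$ be the image of $T^\sharp(t)$ under all the $\iota_\nu$. For fixed $t\neq0$ we claim that
\begin{equation}\label{eq:wlimit}
T^\flat(t)=\lim_{\delta\to0}\sum_\bfa\Bigl(\bigotimes_\nu\delta^{-1}\Pi_\delta\bigl(v_{\nu,\bfa}(t)\bigr)\Bigr)\otimes y_\bfa.
\end{equation}
The entry of $\bfa$ indexed by the tautology of $\nu$ occurs only in $v_{\nu,\bfa}(t)$ and in $y_\bfa$. By \eqref{eq:relation}, subtracting the constant $e_0^{\otimes D_\nu}$ from $\Pi_\delta(v_{\nu,\bfa}(t))$ does not change the sum. Doing this for each $\nu$ in turn, and then letting $\delta\to0$, proves \eqref{eq:wlimit}.

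It follows that $T^\flat(t)$ has border rank at most $(b+1)^{m^*}$ as a tensor with all factors $\CC^2$. The same holds for its limit $T^\flat(0)$. The number of factors is at most
$$
4S(b+1)^5+5S\log_2b\leq C_2S^6/k^5
$$
for a suitable $C_2$. Let $T$ be $T^\flat(0)$ tensored with enough copies of $e_0$ to reach order $d$.

Group the factors coming from $\cF$, together with the added ones, into a space $U$. Group those coming from $\cF'$ into a space $U'$, and the rest into $m^*$ copies of $\CC^b$. The maps $\iota_\nu$ have left inverses, so by Step 2 we can apply Proposition \ref{prop:cactus}. With \eqref{eq:ratio} it gives $\crk(T)\geq2^{2k/3}(b+1)^{m^*}\geq2^{2k/3}\brk(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qubits}]
Let $C$ be as in Lemma \ref{lem:description}, and fix $s$ with $s/(s+6C)>1-\varepsilon$. For $k=h^s$, that lemma and Proposition \ref{prop:qubits} give a ratio of at least $2^{2k/3}$ whenever $d\geq C_sh^{s+6C}$, where $C_s$ depends only on $s$. Given $d$, take the largest such $h$. Then $k=\Omega_s(d^{s/(s+6C)})$, so $2k/3\geq d^{1-\varepsilon}$ for large $d$.
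\end{proof}

\subsection{Further remarks on Theorem \ref{thm:main}}\label{sec:remarks}

The strict submultiplicativity of rank found for $W$-states in \cite{CJZ18} takes a strong form for our tensors.

\begin{remark}
For the tensor $T$ of Theorem \ref{thm:main}, the polynomial \eqref{eq:curve} has degree less than $2^k$. Interpolating $T(t)$ and $T(t)\otimes T(t)$ at nonzero values of $t$, as in \cite{Bin80,CJZ18}, gives
$$
2^{2k/3}r\leq\rk(T)\leq2^kr,\qquad \rk(T\otimes T)\leq2^{k+1}r^2\leq2^{1-k/3}\rk(T)^2.
$$
Since $r=2^{O(k)}$, we get $\rk(T\otimes T)\leq\rk(T)^{2-\varepsilon'}$ for an absolute $\varepsilon'>0$ and all large $d$. The same interpolation shows that any polynomial family of tensors of rank at most $r$ with limit $T$ has degree at least $2^{cd}-1$.
\end{remark}

The constant $c$ given by the proof is very small, and we have not tried to optimize it. The growth of the order, on the other hand, is inherent in the method.

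\begin{remark}
Every system of width $m$ has gap at most $2^m$. Indeed, let $w_X$ be the least level of an element $p$ with $X_p=X$. By \eqref{eq:order}, a visible pair with equal levels has $w(p)=w_{X_p}$. Hence $\mathbf 1(w(p)=w_{X_p})\,\mathbf 1(w(p')=w_{X_p})$ is a $1$-completion with at most $2^m$ distinct nonzero rows. A polynomial separation obtained from Propositions \ref{prop:border} and \ref{prop:cactus} therefore needs $\Omega(\log r)$ factors.
\end{remark}

Our argument does not give a polynomial separation for tensors of fixed order, or for Waring rank. Nor does it decide whether the rank is bounded by some polynomial in the order and the border rank.

\end{document}
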